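\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{S^{n-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}
\title[Entire hypersurfaces with arbitrary data at infinity]{Entire spacelike hypersurfaces of prescribed scalar curvature with arbitrary data at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the data at infinity attained by entire spacelike hypersurfaces of prescribed, pinched, negative scalar curvature in Minkowski space. Those of constant scalar curvature are convex and are classified by their domains of dependence, which are exactly the regular domains other than wedges. For the $k^{th}$ mean curvature, every regular domain carries a unique weak solution, convex and analytic inside the domain. For $k\geq3$ this solution is entire for $C^1$ data, but not always for Lipschitz data.
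\end{abstract}
\maketitle
\noindent\textit{Mathematics Subject Classification (2020):} 35J60, 35D40, 53C42, 53C50.

\section{Introduction}

This article is about the asymptotic Dirichlet problem for curvature equations in the Minkowski space $\R^{n,1}$, $n\geq2$. We write $X=(x,x_{n+1})$ for its points, $\langle X,X\rangle=|x|^2-x_{n+1}^2$ for its metric, and $x\cdot y$ for the Euclidean product of $\R^n$. A $C^2$ function $u$ is \emph{spacelike} if $|Du|<1$, and \emph{entire} if it is defined on $\R^n$. The principal curvatures $\la_1\geq\dots\geq\la_n$ of its graph are the eigenvalues of
\begin{equation}\label{shape}
\frac1{\sqrt{1-|p|^2}}\Big(I+\frac{p\otimes p}{1-|p|^2}\Big)A,\qquad\text{where } p=Du,\ A=D^2u .
\end{equation}
We set $H_k[u]=\sigma_k(\la)$, where $\sigma_k$ is the $k^{th}$ elementary symmetric function. The scalar curvature of the graph is $-2H_2[u]$. The function $u$ is \emph{admissible} for $H_k$ if it is spacelike and $\la$ lies in the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.

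The behaviour at infinity of a $1$-Lipschitz function $u$ on $\R^n$ is recorded by
\[
\ph_u(y)=\sup_{x\in\R^n}\big(x\cdot y-u(x)\big)=\lim_{r\to+\infty}\big(r-u(ry)\big),\qquad y\in\Sph .
\]
We call \emph{datum} any lower semicontinuous function $\ph:\Sph\to\R\cup\{+\infty\}$ which is not identically $+\infty$, and we put
\[
F_\ph=\{\ph<+\infty\},\quad V_\ph(x)=\max_{y\in F_\ph}\big(x\cdot y-\ph(y)\big),\quad \D_\ph=\{x_{n+1}>V_\ph(x)\}.
\]
The \emph{rank} of $\ph$ is the dimension of the affine hull of $F_\ph$. It is at least $2$ exactly when $F_\ph$ has three or more points. The set $\D_\ph$ is called a \emph{regular domain} if the rank is at least $1$, and a \emph{wedge} if the rank is $1$. For the entire hypersurfaces considered below, $\D_{\ph_u}$ is the domain of dependence of the graph of $u$; see \cite{BaSe}.

We begin with the mean curvature and with surfaces, where the picture is complete. After the work of Treibergs \cite{T} and Choi and Treibergs \cite{CT}, Bonsante, Seppi and Smillie \cite{BSS2} proved that every regular domain is the domain of dependence of exactly one entire hypersurface of given constant mean curvature. They obtained the analogous result for the Gauss curvature in $\R^{2,1}$, wedges excepted \cite{BSS1,BSS2}.

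For the scalar curvature, Bayard \cite{Ba1} solved $H_2[u]=H(\cdot,u)$ for $H$ pinched between positive constants and $\ph\in C^2(\Sph)$. In \cite{Ba2} he treated constant $H$ and data with values in $\{0,+\infty\}$. The strongest results are those of Bayard and Seppi \cite{BaSe}. They prove existence for constant $H$ and every datum of rank at least $2$, and for pinched $H$ and data of rank $n$. They prove uniqueness, and foliation of $\D_\ph$, when $\ph$ is finite and continuous, and they exclude wedges when $n=3$. They leave open whether wedges occur for $n\geq4$, and whether non-convex solutions of constant scalar curvature exist.

For general $k$, convex solutions of $H_k[u]=c$ with $\ph\in C^2(\Sph)$ were constructed by Li \cite{L} ($k=n$), Wang and Xiao \cite{WX1}, and Ren, Wang and Xiao \cite{RWX}. In \cite{WX2} the set $F_\ph$ may be a domain with $C^{1,1}$ boundary, and $\ph$ is on $F_\ph$ the restriction of a $C^{2,1}$ function vanishing outside $F_\ph$. Admissible solutions were known to be convex for $k=1$ \cite{T}, and for $k=n-1$ if their principal curvatures are bounded \cite{RWX2}.

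Our first theorem removes every restriction on the datum from the prescribed scalar curvature problem.

\begin{theorem}\label{thmA}
Let $\ph$ be a datum, and let $H\in C^{2,\alpha}_{loc}(\D_\ph)$, $0<\alpha<1$, satisfy $h_1\geq H\geq h_2$ for some positive constants $h_1,h_2$. The problem
\begin{equation}\label{pb}
H_2[u]=H(\cdot,u)\ \text{ in }\R^n,\qquad \ph_u=\ph
\end{equation}
has a spacelike solution if and only if $F_\ph$ contains at least three points. In that case it has an admissible solution in $C^{4,\alpha}_{loc}(\R^n)$. If $H$ is non-decreasing along future-directed timelike segments, the solution is unique.
\end{theorem}

\begin{remark}
If $\ph=-f$ is finite and continuous, Dini's theorem shows that $\ph_u=\ph$ is equivalent to $u(x)-|x|-f(x/|x|)\to0$ as $|x|\to\infty$, which is the condition of \cite{Ba1}. For such data, $\partial H/\partial x_{n+1}\geq0$ is enough for uniqueness \cite{Ba1,BaSe}. We do not know whether it is enough for all data.
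\end{remark}

If $\sigma_2>0$ then $\sigma_1\neq0$. So a hypersurface of negative scalar curvature is admissible up to time reversal, and the next theorem is a complete classification.

\begin{theorem}\label{thmB}
Let $c>0$. The map $u\mapsto\ph_u$ is a bijection from the set of admissible entire solutions of $H_2[u]=c$ onto the set of data of rank at least $2$. All these solutions are convex. For a fixed datum $\ph$ of rank at least $2$, their graphs foliate $\D_\ph$ as $c$ ranges over $(0,+\infty)$.
\end{theorem}

The existence statement in Theorem \ref{thmB} is that of \cite{BaSe}. The other statements follow from a result valid for all $k$. In it, \emph{weak solution} means $1$-Lipschitz viscosity solution on $\R^n$, tested with spacelike functions; see section \ref{seccomp}.

\begin{theorem}\label{thmC}
Let $1\leq k\leq n$, $c>0$, and let $\ph$ be a datum. There is exactly one weak solution $u=u_{\ph,c}$ of $H_k[u]=c$ with $\ph_u=\ph$. It has the following properties.
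\begin{enumerate}
\item[(a)] It is convex and $u\geq V_\ph$. On the open set $\{u>V_\ph\}$ it is an admissible real analytic solution, and $\la_1\leq C(n,k,c)\,(u-V_\ph)^{-3n}$.
\item[(b)] If the rank of $\ph$ is less than $k$, then $u=V_\ph$.
\item[(c)] If the rank of $\ph$ is at least $k$, the hypersurfaces $\D_\ph\cap\operatorname{graph}u_{\ph,c}$, $c>0$, foliate $\D_\ph$.
\end{enumerate}
Every admissible entire solution of $H_k[u]=c$ is one of the functions $u_{\ph,c}$; in particular it is convex and determined by $\ph_u$. There is one with datum $\ph$ if and only if $u_{\ph,c}>V_\ph$ on $\R^n$.
\end{theorem}

Foliations are understood in the topological sense. For $k\leq2$, the inequality $u_{\ph,c}>V_\ph$ holds as soon as the rank is at least $k$, by \cite{BSS2,BaSe}. This fails for every $k\geq3$, and our last theorem locates the threshold at Lipschitz data.

\begin{theorem}\label{thmD}
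Let $3\leq k\leq n$. There are positive constants $\kappa$ and $K$, depending only on $n$ and $k$, with the following properties. The equation $H_k[u]=c$ has an admissible entire solution with datum $\ph$ in each of these two cases:
\begin{enumerate}
\item[(i)] $F_\ph$ is a compact $C^1$ submanifold of $\Sph$ of dimension at least $k-1$, possibly with boundary, and $\ph$ is $C^1$ on $F_\ph$;
\item[(ii)] $\ph$ is finite and $L$-Lipschitz, with $L<\kappa c^{-1/k}$.
\end{enumerate}
It has none if, for some $y_0\in F_\ph$,
\begin{equation}\label{corner}
\liminf_{y\to y_0}\frac{\ph(y)-\ph(y_0)}{|y-y_0|}>Kc^{-1/k}.
\end{equation}
\end{theorem}

\begin{remark}
For $\ph(y)=|y-y_0|$ there is thus an entire solution for small $c$, and none for large $c$. There is none for any $c$ if $\ph(y)=|y-y_0|^\gamma$ with $0<\gamma<1$, or if $F_\ph$ has an isolated point. Non-existence for $k=n\geq3$ was found earlier, in the cocompact setting, by Bonsante and Fillastre \cite{BF}. For $k\geq3$ we do not obtain a necessary and sufficient condition which can be read directly on $\ph$.
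\end{remark}

Section \ref{seccomp} contains a comparison principle which needs no completeness, convexity or curvature bound. In section \ref{secconstr} we construct the solutions, assuming two $C^2$ estimates. These are proved in section \ref{secC2}. Section \ref{seccontact} studies the contact of the solutions with $\partial\D_\ph$, and completes the proofs of Theorems \ref{thmB}, \ref{thmC} and \ref{thmD}.

\section{The comparison principle}\label{seccomp}

Recall that $\sigma_k$ vanishes on $\partial\Gamma_k$, that it has positive partial derivatives in $\Gamma_k$, and that $\sigma_k^{1/k}$ is concave there. For $|p|<1$ and $A$ symmetric, let $\la$ be the eigenvalues of (\ref{shape}). Set $G(p,A)=\sigma_k(\la)$ if $\la\in\Gamma_k$, and $G(p,A)=0$ otherwise. The function $G$ is continuous, and non-decreasing in $A$.

Let $f$ be a positive continuous function on $\R^n$. A $1$-Lipschitz function $u:\R^n\to\R$ is a \emph{weak subsolution} of $H_k[u]=f$ if
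\[
G(D\psi(x),D^2\psi(x))\geq f(x)
\]
whenever $\psi$ is spacelike near $x$ and $u-\psi$ has a local maximum at $x$. \emph{Weak supersolutions} are defined with local minima and the reverse inequality, and a \emph{weak solution} is both. Admissible entire solutions are weak solutions. Since $|p|<1$ is an open condition, the usual arguments \cite{CIL} apply: the inequalities extend to the elements $(p,A)$ of the closed semijets with $|p|<1$, and they pass to locally uniform limits.

These notions are invariant under the isometries of $\R^{n,1}$ which preserve the time orientation, $f$ being viewed as a function on the graph. Such isometries also act on data, because $\ph_u$ describes the family of null hyperplanes lying below the graph of $u$. The translation by $(z,t)$ adds $z\cdot y-t$ to the datum.

We put $\rho_c=\big(\binom nk/c\big)^{1/k}$, so that the hyperboloid $\sqrt{\rho_c^2+|x|^2}$ solves $H_k=c$.

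\begin{lemma}\label{lemcone}
Let $u$ be $1$-Lipschitz on $\R^n$, and $V=V_{\ph_u}$, with $V=-\infty$ if $\ph_u\equiv+\infty$.
\begin{enumerate}
\item[(a)] We have $u\geq V$, and $u>V$ if $u$ is spacelike.
\item[(b)] If $t>V(z)$, the set $\{x:\ u(x)\geq t+|x-z|\}$ is compact.
\item[(c)] If $u$ is a weak subsolution of $H_k[u]=h$, with $h>0$ constant, and $t\geq V(z)$, then $u(x)\leq t+\sqrt{\rho_h^2+|x-z|^2}$ for all $x$. In particular $\ph_u$ is a datum and $u\leq V+\rho_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The inequality is clear. At a point where $u=V$, a null hyperplane touches the graph from below, so $u$ is not spacelike there.

(b) Suppose that the set contains points $x_j\to\infty$, with $(x_j-z)/|x_j-z|\to y$. For every $x$,
\[
u(x)\geq t+|x_j-z|-|x_j-x|\longrightarrow t+y\cdot(x-z).
\]
Hence $\ph_u(y)\leq y\cdot z-t$ and $V(z)\geq t$, a contradiction.

(c) We may assume $t>V(z)$. If the inequality fails, then by (b) the function $(u(x)-t)^2-|x-z|^2$ has a maximum $b^2>\rho_h^2$ on the set in (b). The hyperboloid $t+\sqrt{b^2+|x-z|^2}$ then touches $u$ from above, although its $H_k$ is less than $h$. This is impossible.
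\end{proof}

\begin{proposition}\label{comp}
Let $u$ be a weak subsolution of $H_k[u]=f$, with $h=\inf f>0$, and $v$ a weak supersolution of $H_k[v]=g$. Assume that $f(x)\geq g(y)$ whenever $u(x)-v(y)>|x-y|$. If $\ph_v\leq\ph_u$, then $u\leq v$.
\end{proposition}

The idea of maximizing the Lorentzian distance between the two graphs is taken from the mean curvature case \cite{BSS2}, where it is combined with the Omori--Yau principle. Here we move an almost maximizing pair of points to a fixed position by an isometry, and then argue locally.

\begin{proof}
Suppose that $u>v$ somewhere, and define $d>0$ by
\[
d^2=\sup\big\{(u(x)-v(y))^2-|x-y|^2:\ u(x)>v(y)\big\}.
\]
Since $v\geq V_{\ph_v}\geq V_{\ph_u}$, Lemma \ref{lemcone}(c) gives $d\leq\rho_h$. Choose pairs of points on the two graphs at Lorentzian distance $d_j\to d$. Applying an isometry to each pair, we get subsolutions $u_j$ and supersolutions $v_j$, with transported right-hand sides $f_j,g_j$, such that
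\[
v_j(0)=0,\qquad u_j(0)=d_j,\qquad u_j(x)-v_j(y)\leq\sqrt{d^2+|x-y|^2}\quad\text{for all }x,y.
\]
Let $\eps_j=\sqrt{d-d_j}+1/j$. The function
\[
u_j(x)-v_j(y)-\sqrt{d^2+|x-y|^2}-\eps_j(|x|^2+|y|^2)
\]
attains its maximum, which is at least $d_j-d$, at some point $(x_j,y_j)$. Thus $\eps_j(|x_j|^2+|y_j|^2)\leq d-d_j$, so $x_j,y_j\to0$ and $u_j(x_j)-v_j(y_j)\to d$. For large $j$ we therefore have $f_j(x_j)\geq g_j(y_j)$.

The theorem on sums \cite[Theorem 3.2]{CIL}, with parameter $1/j$, gives $(p_j,A_j)$ in the closed superjet of $u_j$ at $x_j$ and $(q_j,B_j)$ in the closed subjet of $v_j$ at $y_j$, such that $p_j,q_j\to0$ and
\begin{equation}\label{sums}
A_j\xi\cdot\xi-B_j\zeta\cdot\zeta\leq\frac1d|\xi-\zeta|^2+o(1)\big(|\xi|^2+|\zeta|^2\big)
\end{equation}
uniformly in $\xi,\zeta\in\R^n$. Consequently
\begin{equation}\label{GG}
G(p_j,A_j)\geq h,\qquad G(p_j,A_j)\geq f_j(x_j)\geq g_j(y_j)\geq G(q_j,B_j).
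\end{equation}
With $\zeta=0$, (\ref{sums}) bounds $A_j$ from above. By (\ref{GG}) the matrix (\ref{shape}) associated with $(p_j,A_j)$ has positive trace, so $A_j$ is bounded. Along a subsequence $A_j\to A$, with $G(0,A)\geq h$. In particular the eigenvalues of $A$ lie in $\Gamma_k$, and $A\neq0$.

Fix $s>0$ with $s(\|A\|+1/d)\leq1$, and take $\xi=\zeta+sA\zeta$ in (\ref{sums}). This gives
\[
B_j\geq A+2sA^2+s^2A^3-\frac{s^2}dA^2-o(1)I\geq A+sA^2-o(1)I .
\]
Hence $\liminf G(q_j,B_j)\geq G(0,A+sA^2)>G(0,A)=\lim G(p_j,A_j)$, which contradicts (\ref{GG}).
\end{proof}

\section{The construction of the solutions}\label{secconstr}

Let $\ph$ be a datum. We fix smooth functions $\ph_j$ on $\Sph$ increasing pointwise to $\ph$, and write $V=V_\ph$, $V_j=V_{\ph_j}$. By compactness of $\Sph$ and lower semicontinuity, $V_j$ decreases to $V$. The convergence is locally uniform since these functions are $1$-Lipschitz.

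\subsection{Constant curvature}\label{subconst}

We start from the following case of \cite[Theorem 1]{RWX}: for $1\leq k\leq n$, $c>0$ and $f\in C^2(\Sph)$, there is a convex spacelike entire solution of $H_k[u]=c$ such that $u(x)-|x|-f(x/|x|)\to0$ at infinity. It is smooth by elliptic regularity. We also need the next estimate, proved in section \ref{secC2}. Its constant does not depend on the datum.

\begin{proposition}\label{estconvex}
Let $u$ be a smooth convex spacelike entire solution of $H_k[u]=c$ with $\ph_u$ bounded. Then $\la_1\leq C(n,k,c)\,(u-V_{\ph_u})^{-3n}$ on $\R^n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmC}, except (c)]
Uniqueness follows from Proposition \ref{comp}. Let $U_j$ be the solution given by \cite{RWX} for $f=-\ph_j$, so that $\ph_{U_j}=\ph_j$. By Proposition \ref{comp} the sequence $U_j$ is non-increasing, and $U_j\geq V_j\geq V$. It thus converges locally uniformly to a convex weak solution $u$. From $u\geq V$ we get $\ph_u\leq\ph$, and from $u\leq U_j$ we get $\ph_u\geq\ph_j$. So $\ph_u=\ph$.

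On a compact subset $E$ of $\{u>V\}$, the gradients $|DU_j|$ stay bounded away from $1$. Otherwise, along a subsequence, there are points $x_j\to x\in E$ with $DU_j(x_j)\to y\in\Sph$. By convexity $u(x')\geq u(x)+y\cdot(x'-x)$ for all $x'$, whence $V(x)\geq u(x)$, which is false. For large $j$, Proposition \ref{estconvex} bounds the principal curvatures of $U_j$ on $E$, so they remain in a compact subset of $\Gamma_k$. The Evans--Krylov and Schauder estimates \cite{GT} show that $U_j\to u$ smoothly on $\{u>V\}$. There $u$ is a smooth solution of an analytic elliptic equation, so it is analytic. This proves (a).

Let $m$ be the rank of $\ph$, and $P$ the linear span of the vectors $(y,1)$, $y\in F_\ph$. Translations by vectors of $P^\perp$, a space of dimension $n-m$, do not change $\ph$. By uniqueness they preserve the graph of $u$. So at most $m$ principal curvatures are non-zero at any point of $\{u>V\}$. If $m<k$ this set must be empty, which is (b).

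Finally, an admissible entire solution $u$ is a weak solution. By Lemma \ref{lemcone}, $\ph_u$ is a datum and $u>V_{\ph_u}$. With uniqueness and (a), this gives the last assertions of the theorem.
\end{proof}

\subsection{Prescribed scalar curvature}

Here $k=2$. We use three known results.

\smallskip
\noindent(R1) \cite[Theorem 1.1]{BaSe} If $\ph$ has rank at least $2$ and $c>0$, there is an admissible entire solution of $H_2[u]=c$ with $\ph_u=\ph$. By Theorem \ref{thmC}, this says that $u_{\ph,c}>V_\ph$.

\smallskip
\noindent(R2) \cite[Theorem 1.2]{Ba1} If $H\in C^{2,\alpha}(\R^{n,1})$ is pinched between positive constants and $\ph\in C^2(\Sph)$, then (\ref{pb}) has an admissible solution of class $C^{4,\alpha}$.

\smallskip
\noindent(R3) \cite[section 4]{Ba1} Let $u\in C^4(\overline B)$ be an admissible solution of $H_2[u]=H(\cdot,u)$ on a ball $B$. Let $\psi$ be smooth and spacelike on $\overline B$, with $\psi>u$ on $\partial B$, and let $\delta>0$. Then $|Du|\leq1-\theta$ on $\{u\geq\psi+\delta\}$. The number $\theta>0$ depends only on $B$, $\psi$, $\delta$, an upper bound for $|u|$, and bounds for $1/H$ and $|DH|$ on the region $\{x\in\overline B,\ \psi(x)\leq x_{n+1}\leq u(x)\}$.

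\smallskip
The $C^2$ estimate of Urbas \cite{U}, used in \cite{Ba1,BaSe}, requires a uniformly convex function lying above the solution on a given ball and below it far away. No such function need exist when the rank is less than $n$. We replace it with the cut-off function
\begin{equation}\label{cutoff}
\eta(X)=A-x_{n+1}+a\Big(x_1^2+x_2^2-\frac{\langle X,X\rangle}{8n}\Big),\qquad A,a>0 .
\end{equation}

\begin{proposition}\label{estscal}
Let $\Omega\subset\R^n$ be open and bounded, and $u\in C^4(\overline\Omega)$ an admissible solution of $H_2[u]=H(\cdot,u)$ with $|Du|\leq1-\theta$. Suppose that $\eta(x,u(x))<0$ on $\partial\Omega$. Then $\la_1\eta^\beta\leq C$ on the part of the graph where $\eta>0$. The constants $\beta$ and $C$ depend only on $n,\theta,A,a$, a bound for $|x|+|u|$ on $\Omega$, and bounds for $H$, $1/H$, $|DH|$, $|D^2H|$ along the graph.
\end{proposition}

The proof is in section \ref{secC2}.

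\begin{proof}[Proof of Theorem \ref{thmA}]
\emph{Necessity and uniqueness.} Let $w$ be any admissible entire function with $H_2[w]\geq h_2$. Lemma \ref{lemcone} and Proposition \ref{comp} give $V_{\ph_w}<w\leq u_{\ph_w,h_2}$. By Theorem \ref{thmC}(b), $\ph_w$ has rank at least $2$.

Now let $u$ be a spacelike solution of (\ref{pb}). Either $u$ or $-u$ is admissible. In the second case, the graph of $u$ would lie below two non-parallel null hyperplanes. It also lies above a null hyperplane, since $F_\ph\neq\emptyset$, and this is impossible. So $u$ is admissible and $\ph$ has rank at least $2$. If $u,v$ are two solutions and $H$ is non-decreasing along future-directed timelike segments, Proposition \ref{comp} applies with $f=H(\cdot,u)$ and $g=H(\cdot,v)$, because $\D_\ph$ is convex. Thus $u\leq v$, and $u=v$ by symmetry.

\emph{Approximation.} Suppose that $F_\ph$ contains three points $y_0,y_1,y_2$. After a Lorentz transformation, the corresponding null vectors span the $(x_1,x_2,x_{n+1})$-space and their sum is vertical. The origin is then interior to the triangle $y_0y_1y_2\subset\R^2$. After a vertical translation we have, for some $\gamma>0$,
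\begin{equation}\label{proper}
V(x)\geq\gamma\sqrt{x_1^2+x_2^2}.
\end{equation}
Let $\chi_j$ be smooth functions with values in $[0,1]$ and compact support in $\D_\ph$, equal to $1$ on any given compact subset of $\D_\ph$ for large $j$. Let $u_j$ be given by (R2) for the datum $\ph_j$ and the function $\chi_jH+(1-\chi_j)h_1$. By Proposition \ref{comp},
\[
u_{\ph_j,h_1}\leq u_j\leq u_{\ph_j,h_2}.
\]
By subsection \ref{subconst}, a subsequence of $u_j$ converges locally uniformly to a function $u$ with $u_{\ph,h_1}\leq u\leq u_{\ph,h_2}$. Hence $\ph_u=\ph$, and $u>V$ by (R1). Over any bounded set, and for large $j$, the graph of $u_j$ therefore lies in a fixed compact subset of $\D_\ph$, and $H_2[u_j]=H(\cdot,u_j)$ there.

\emph{The gradient estimate.} Given $z\in\R^n$, choose $t$ and $\eps>0$ with $V(z)<t<t+\eps<u(z)$, and set $\psi=t+\sqrt{\eps^2+|x-z|^2}$. The graph of $\psi$ lies in $\D_\ph$. By Lemma \ref{lemcone}(b), $\psi>u$ on the boundary of a large ball centred at $z$. So (R3) bounds $|Du_j|$ away from $1$ near $z$, uniformly for large $j$.

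\emph{The $C^2$ estimate.} Let $B$ be a ball, and $A=3+\sup_Bu$. Choose $a>0$ so small that $\eta(x,u(x))\geq2$ on $B$ and $a(4A^2/\gamma^2+A^2)\leq A/2$. By (\ref{proper}),
\[
\eta(X)\leq\frac{3A}2-x_{n+1}-\frac a{8n}|x|^2\qquad\text{on }\D_\ph\cap\{x_{n+1}\leq2A\}.
\]
For $R$ large, the set $\Omega=\{|x|<R,\ u<2A\}$ thus contains $B$, and $\eta(x,u(x))\leq-A/2$ on $\partial\Omega$. For large $j$, Proposition \ref{estscal} applies to $u_j$ on $\Omega$, and $\eta(x,u_j(x))\geq1$ on $B$. So $\la_1$ is uniformly bounded on $B$. So are the other principal curvatures, since $\sigma_1>0$.

The Evans--Krylov and Schauder estimates now give local $C^{4,\alpha}$ bounds, and $u$ is an admissible solution of (\ref{pb}).
\end{proof}

\section{The uniform $C^2$ estimates}\label{secC2}

\subsection{The maximum condition}

Let $k\geq2$, and let $M$ be an admissible $C^4$ graph, with future unit normal $N$ and second fundamental form $h_{ij}$. In this subsection $H$ denotes the function $\sigma_k(\la)$ on $M$. At a given point we use an orthonormal frame $e_1,\dots,e_n$ of principal directions. Indices on functions, and indices after a semicolon, denote covariant derivatives on $M$. The Gauss and Weingarten formulas read $X_{ij}=h_{ij}N$ and $N_i=\la_ie_i$. We set
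\[
s_i=\frac{\partial\sigma_k}{\partial\la_i}>0,\qquad s_{il}=\frac{\partial^2\sigma_k}{\partial\la_i\partial\la_l}\geq0,\qquad L\eta=\sum_is_i\eta_{ii}.
\]
We have $\sum s_i\la_i=kH$, $s_{ii}=0$ and $s_l-s_1=(\la_1-\la_l)s_{1l}$.

\begin{lemma}\label{lemmax}
Let $\eta$ be a positive $C^2$ function and $\beta>0$. At a local maximum of $\la_1\eta^\beta$, let $\mu$ be the multiplicity of $\la_1$, and put $t_i=-\beta\eta_i/\eta$, $\xi_i=h_{ii;1}$ and
\[
\Q=-\sum_{i,l}s_{il}\xi_i\xi_l+2\sum_{l>\mu}\frac{s_l\xi_l^2}{\la_1-\la_l}.
\]
Then $\sum s_i\xi_i=\nabla_1H$ and $\xi_1=\la_1t_1$. If $\mu>1$, then $t_1=\dots=t_\mu=0$. Moreover
\begin{multline}\label{max}
\beta\frac{L\eta}\eta+\sum_is_i\la_i^2+\frac{\Q}{\la_1}+\sum_{l>\mu}\frac{2\la_1}{\la_1-\la_l}s_lt_l^2\\
\leq\Big(1+\frac1\beta\Big)\sum_is_it_i^2+kH\la_1-\frac{\nabla^2_{11}H}{\la_1}.
\end{multline}
\end{lemma}

\begin{proof}
A constant multiple $\psi$ of $\eta^{-\beta}$ touches $\la_1$ from above. At the point, $\psi_i=\la_1t_i$ and
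\begin{equation}\label{m1}
\beta\frac{L\eta}\eta+\frac{L\psi}{\la_1}=\Big(1+\frac1\beta\Big)\sum_is_it_i^2 .
\end{equation}
By the lemma of Brendle, Choi and Daskalopoulos on functions touching an extreme eigenvalue \cite[Lemma 5]{BCD},
\[
h_{pq;i}=\psi_i\delta_{pq}\quad(p,q\leq\mu),\qquad \psi_{ii}\geq h_{11;ii}+2\sum_{l>\mu}\frac{h_{1l;i}^2}{\la_1-\la_l}.
\]
The tensor $h_{ij;l}$ is symmetric by the Codazzi equations. So $\xi_1=\la_1t_1$, and for $1<l\leq\mu$ we get $\psi_l=h_{1l;1}=0$ and $\psi_1=h_{ll;1}=h_{1l;l}=0$. Keeping only the terms $i=l$ and $i=1$ in the double sum,
\begin{equation}\label{m2}
L\psi\geq\sum_is_ih_{11;ii}+2\sum_{l>\mu}\frac{s_l\xi_l^2+s_1\la_1^2t_l^2}{\la_1-\la_l}.
\end{equation}
The Gauss equation in $\R^{n,1}$ gives $h_{11;ii}=h_{ii;11}+\la_1\la_i^2-\la_1^2\la_i$. Differentiating $\sigma_k=H$ once gives $\sum s_i\xi_i=\nabla_1H$, and differentiating twice gives
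\[
\sum_is_ih_{ii;11}=\nabla^2_{11}H-\sum_{i,l}s_{il}\xi_i\xi_l+\sum_{i,l}s_{il}h_{il;1}^2 .
\]
The last sum is at least $2\sum_{l>\mu}(s_l-s_1)\la_1^2t_l^2/(\la_1-\la_l)$. Substituting in (\ref{m2}) and then in (\ref{m1}), we obtain (\ref{max}).
\end{proof}

\subsection{Convex solutions of constant curvature}

We need a quantitative concavity inequality. Inequalities of this type go back to Guan, Ren and Wang \cite{GRW}; see \cite{Y} for recent versions without convexity. We give a short proof of the case we use.

\begin{lemma}\label{lemconc}
Let $k\geq2$ and $\delta=1/(3k)$. Suppose that $\la_1\geq\dots\geq\la_n\geq0$, $\sigma_k(\la)=1$ and $\la_1\geq4kn^2$. If $\sum s_i\xi_i=0$, then
\[
-\sum_{i,l}s_{il}\xi_i\xi_l+\frac2{\la_1}\sum_{l>1}s_l\xi_l^2\geq(1+\delta)\frac{s_1\xi_1^2}{\la_1}.
\]
\end{lemma}

\begin{proof}
By continuity we may assume $\la_n>0$. Let $P$ and $R$ be the functions $\sigma_{k-1}$ and $\sigma_k$ of the variables $(\la_2,\dots,\la_n)$, and put $w=1/P$, $q=R/P$. Since $\sigma_k=\la_1P+R$, we have $s_1=P$, and the level set $\sigma_k=1$ is the graph $\la_1=w-q$. Denote by a dot the derivative in the direction $(\xi_2,\dots,\xi_n)$. Differentiating along this graph,
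\[
\xi_1=\dot w-\dot q,\qquad -\sum_{i,l}s_{il}\xi_i\xi_l=s_1(\ddot w-\ddot q).
\]
The functions $P^{1/(k-1)}$ and $q$ are concave on the positive cone \cite{ML}. Hence $\ddot w\geq\frac k{k-1}\dot w^2/w$ and $\ddot q\leq0$. Being concave and non-negative on that cone, $q$ is non-decreasing in each variable.

For at most $n$ positive numbers, $\sigma_j/\sigma_{j-1}$ is at most $n$ times the $j^{th}$ largest of them. Since $\la_k\leq1$, this gives $q\leq n$ and $R_l\leq nP_l$, where the index $l>1$ denotes $\partial/\partial\la_l$. In particular $w=\la_1+q\leq(1+\delta)\la_1$. As $(1+\delta)^3(1-1/k)\leq1$, we deduce
\begin{equation}\label{c1}
(1+\delta)^2\frac{s_1\dot w^2}{\la_1}\leq-\sum_{i,l}s_{il}\xi_i\xi_l .
\end{equation}
Next, $0\leq q_l\leq R_l/P\leq1$ and $s_l\geq\la_1P_l$. So $q_l^2\leq nP_l/P\leq ns_l/(\la_1s_1)$, and
\begin{equation}\label{c2}
s_1\dot q^2\leq\frac{n^2}{\la_1}\sum_{l>1}s_l\xi_l^2 .
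\end{equation}
Finally $(1+\delta)\xi_1^2\leq(1+\delta)^2\dot w^2+8k\dot q^2$. The lemma follows from (\ref{c1}), (\ref{c2}) and $8kn^2/\la_1\leq2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{estconvex}]
By scaling we may assume $c=1$. Write $V=V_{\ph_u}$. If $k=1$, then $\la_1\leq1$ and $u-V\leq\rho_1$, so we assume $k\geq2$. Fix $z\in\R^n$ and $t$ with $V(z)<t<u(z)$. We take as cut-off the support function with respect to the point $Z=(z,t)$:
\[
\eta=\langle Z-X,N\rangle=\frac{u(x)+Du(x)\cdot(z-x)-t}{\sqrt{1-|Du(x)|^2}}.
\]
Note that $\eta\geq u(z)-t$ at $x=z$. By Lemma \ref{lemcone}(c), the point $Z+\rho_1N$ lies on or above the graph, hence on or above the tangent plane at $X$. This means $\langle Z+\rho_1N-X,N\rangle\leq0$, that is, $\eta\leq\rho_1$.

The set $\{\eta\geq0\}$ is compact. Indeed, suppose that it contains points $x_j\to\infty$. Since $\ph_u$ is bounded, $u(x_j)/|x_j|\to1$. By convexity, a subsequence of $Du(x_j)$ then converges to some $y\in\Sph$. The tangent planes at $x_j$ lie below the graph and pass through or above $Z$. In the limit $u(x)\geq t+y\cdot(x-z)$ for all $x$, contradicting $t>V(z)$.

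Let $\beta=3n$, and consider a point where $\la_1\eta^\beta$ attains its maximum on $\{\eta\geq0\}$. We have
\[
\eta_{ii}=\sum_lh_{ii;l}\langle Z-X,e_l\rangle-\la_i+\la_i^2\eta,\qquad\text{so}\qquad L\eta=\eta\sum_is_i\la_i^2-k .
\]
Suppose that $\la_1\geq4kn^2$ at this point. If $\mu=1$, Lemma \ref{lemconc} gives $\Q/\la_1\geq(1+1/\beta)s_1t_1^2$. If $\mu>1$, then $\Q\geq0$ by concavity of $\sigma_k^{1/k}$, and $t_1=\dots=t_\mu=0$. For $l>\mu$ we have $2\la_1/(\la_1-\la_l)\geq2$. So all the terms in $t_i$ can be dropped from (\ref{max}), which leaves
\[
(1+\beta)\sum_is_i\la_i^2\leq k\la_1+\frac{\beta k}\eta .
\]
The number $s_1\la_1$ is the largest of the $s_i\la_i$, whose sum is $k$. Thus $\sum s_i\la_i^2\geq k\la_1/n$, and $\la_1\eta\leq2n$.

Since $\eta\leq\rho_1$, the maximum of $\la_1\eta^\beta$ is in all cases at most $C(n,k)$. We evaluate at $x=z$ and let $t\to V(z)$.
\end{proof}

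\subsection{Prescribed scalar curvature}

\begin{proof}[Proof of Proposition \ref{estscal}]
The scheme is that of Urbas \cite{U}; the new point is that (\ref{Leta}) below holds for the function (\ref{cutoff}). Constants $C_i$ depend on the quantities listed in the statement, but not on $\beta$.

Here $s_i=\sigma_1-\la_i$ and $\sum s_i=(n-1)\sigma_1$. From $|\la|<\sigma_1$ we get $\la_1<\sigma_1$ and $\la_2\leq\sigma_1/\sqrt2$, so $s_l\geq\sigma_1/4$ for $l\geq2$. Choose a linear function $\ell=x_1\cos\omega+x_2\sin\omega$ with $d\ell(e_1)=0$. Its gradient on the graph satisfies $|\nabla\ell|^2=1+d\ell(N)^2\geq1$. Therefore
\[
\sum_is_i\big(dx_1(e_i)^2+dx_2(e_i)^2\big)\geq\sum_{l\geq2}s_l\,d\ell(e_l)^2\geq\frac{\sigma_1}4 .
\]
By the Gauss formula $\eta_{ii}=D^2\eta(e_i,e_i)+\la_i\,d\eta(N)$. Hence
\begin{equation}\label{Leta}
L\eta\geq2a\Big(\frac{\sigma_1}4-\frac{\sigma_1}8\Big)+2H\,d\eta(N)\geq\frac a4\la_1-C_1 .
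\end{equation}

Let $\beta\geq2$, and consider a maximum point of $\la_1\eta^\beta$ in $\{\eta>0\}$. Concavity of $\sigma_2^{1/2}$ gives $\Q\geq-(\nabla_1H)^2/(2H)$. Also $|\nabla^2_{11}H|\leq C_2(1+\la_1)$ and $n\la_1\geq\sqrt{2H}$. Thus
\[
2H\la_1-\frac{\nabla^2_{11}H+\Q}{\la_1}\leq C_3\la_1 .
\]
We have $|t_i|\leq C_4\beta/\eta$. We may assume $\la_1\eta\geq6C_4\beta$, since otherwise the estimate holds. Then $|t_i|\leq\la_1/6$.

If $|\la_i|\geq\la_1/3$, it follows that $(1+1/\beta)t_i^2\leq\la_i^2$. If $|\la_i|<\la_1/3$, then $i>\mu$ and $2\la_1/(\la_1-\la_i)\geq3/2\geq1+1/\beta$. So (\ref{max}) and (\ref{Leta}) give
\[
\beta\Big(\frac a4\la_1-C_1\Big)\leq C_3\la_1\eta\leq C_5\la_1 .
\]
With $\beta=\max(2,8C_5/a)$ we obtain $\la_1\leq8C_1/a$ at the maximum point.
\end{proof}

\section{Contact with the boundary of the domain}\label{seccontact}

\subsection{A lower bound for the curvature}

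The following lemma is a Lorentzian version of a classical volume estimate for Monge--Amp\`ere equations. It says that a solution which passes close to $k+1$ null support hyperplanes in general position has large curvature.

\begin{lemma}\label{lemdet}
Let $u=u_{\ph,c}$ and $t\geq u(z)$. Let $y_0,\dots,y_k\in F_\ph$ form a set of diameter $d$, and let $m>0$ satisfy $\ph(y_i)-z\cdot y_i+t\leq m$ for all $i$. Then
\begin{equation}\label{det}
\Big|\det\big(|y_i-y_j|^2\big)_{0\leq i,j\leq k}\Big|\leq C(n,k)\,c\,m^kd^{\,k+2}.
\end{equation}
\end{lemma}

\begin{proof}
Translate $(z,t)$ to the origin. The null vectors $v_i=(y_i,1)/m$ satisfy $\langle X,v_i\rangle\leq1$ on the graph, and $\langle v_i,v_j\rangle=-|y_i-y_j|^2/(2m^2)$. We may assume that $\Delta=|\det\langle v_i,v_j\rangle|$ is not zero. Then $\sum v_i$ is timelike, of length $T\leq(k+1)d/m$. It suffices to prove $\Delta\leq CcT^{k+2}$.

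After a Lorentz transformation, $v_i=(w_i,\tau_i)$ with $w_i\in\R^k\times\{0\}$, $|w_i|=\tau_i$, $\sum w_i=0$ and $\sum\tau_i=T$. We still have $u(0)\leq0$, and $\Delta=T^2\det(w_1,\dots,w_k)^2$. Write $x=(x',x'')\in\R^k\times\R^{n-k}$. Summing the inequalities $x'\cdot w_i\leq1+\tau_iu(x)$ gives $u\geq-(k+1)/T$, and therefore $x'\cdot w_i\leq k+2+Tu(x)$.

The Euclidean norm of $k+1$ numbers with sum zero is at most $k+1$ times their maximum. Hence
\[
u(x)\geq|Bx'|-b,\qquad b=\frac{k+2}T,\qquad B=\frac1{(k+1)T}\Big(\sum_{i=0}^kw_i\otimes w_i\Big)^{1/2}.
\]
Note that $\|B\|\leq1/2$ and $\det B^2\geq\Delta\,T^{-2}((k+1)T)^{-2k}$.

For $0<\eps<1/4$, let $\psi=\frac12\sqrt{b^2+|Bx'|^2}-\eps\sqrt{1+|x''|^2}$, so that $|D\psi|\leq1/2$. We have
\[
u-\psi\geq\tfrac12|Bx'|-\tfrac32b+\eps\sqrt{1+|x''|^2},\qquad (u-\psi)(0)\leq-\tfrac12b+\eps .
\]
So $u-\psi$ attains its minimum, at a point where $|Bx'|\leq2b$. At that point $D^2\psi\geq\operatorname{diag}\big(B^2/(24b),-\eps I\big)$ and $G(D\psi,D^2\psi)\leq c$. Let $\eps\to0$. When $A\geq0$, the ordered eigenvalues of (\ref{shape}) are at least those of $A$. We conclude that $c\geq(24b)^{-k}\det B^2$, which gives $\Delta\leq CcT^{k+2}$.
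\end{proof}

\subsection{The foliation}

\begin{proof}[Proof of Theorem \ref{thmC}(c)]
By Proposition \ref{comp}, $u_{\ph,c}$ is non-increasing in $c$. It depends continuously on $c$. Indeed, if $c_j\to c$, any locally uniform limit of a subsequence of $u_{\ph,c_j}$ is a weak solution for $c$ lying between $u_{\ph,2c}$ and $u_{\ph,c/2}$, so it is $u_{\ph,c}$. If $c<c'$ and $u_{\ph,c}(x)=u_{\ph,c'}(x)>V_\ph(x)$, the two functions are smooth near $x$ and the first touches the second from above. This forces $c\geq c'$. So $u_{\ph,c}(x)$ is strictly decreasing in $c$ as long as it exceeds $V_\ph(x)$.

As $c\to\infty$, $u_{\ph,c}\to V_\ph$ by Lemma \ref{lemcone}(c). Since the rank is at least $k$, there are affinely independent points $y_0,\dots,y_k$ in $F_\ph$. The vectors $(y_i,1)$ form a basis of a Lorentzian subspace, so the determinant in (\ref{det}) is not zero. Lemma \ref{lemdet} then shows that $u_{\ph,c}(x)\to+\infty$ as $c\to0$.

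Thus $(x,c)\mapsto(x,u_{\ph,c}(x))$ is a continuous bijection from the open set $\{(x,c):u_{\ph,c}(x)>V_\ph(x)\}$ onto $\D_\ph$. It is a homeomorphism by invariance of domain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thmC}, the admissible entire solutions are the functions $u_{\ph,c}$ which satisfy $u_{\ph,c}>V_\ph$, and they are convex. By Theorem \ref{thmC}(b) and (R1), this inequality holds exactly when the rank is at least $2$. The foliation is given by Theorem \ref{thmC}(c).
\end{proof}

\subsection{Existence of entire solutions for $k\geq3$}

\begin{proof}[Proof of Theorem \ref{thmD}, cases (i) and (ii)]
Suppose that $u_{\ph,c}(z)=V_\ph(z)=t$ for some $z$. The function $g(y)=\ph(y)-z\cdot y+t$ is non-negative and vanishes at some $y_0\in F_\ph$. Choose orthonormal vectors $E_1,\dots,E_{k-1}$ tangent to $F_\ph$ at $y_0$. If $y_0$ is a boundary point of $F_\ph$, take $E_1,\dots,E_{k-2}$ tangent to the boundary and $E_{k-1}$ pointing inward. For $0<\eps\leq1$, set
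\[
\zeta_0=0,\quad\zeta_1=E_1,\quad\zeta_2=-E_1,\quad\zeta_i=E_{i-1}\ \ (3\leq i\leq k-1),\quad\zeta_k=\eps E_{k-1}.
\]
View the $\zeta_i$ as points of $\R^{k-1}$. The square matrix with rows $(1,\zeta_i,|\zeta_i|^2)$ has determinant $\pm2\eps$. From $|\zeta_i-\zeta_j|^2=|\zeta_i|^2+|\zeta_j|^2-2\zeta_i\cdot\zeta_j$ we then get $|\det(|\zeta_i-\zeta_j|^2)|=2^{k+1}\eps^2$.

As $r\to0^+$, there are points $y_i=y_0+r\zeta_i+o(r)$ in $F_\ph$, and their diameter is at most $3r$. If $\max_ig(y_i)\leq r(\Lambda+o(1))$ for some $\Lambda\geq0$, Lemma \ref{lemdet} gives in the limit
\begin{equation}\label{final}
\eps^2\leq C(n,k)\,c\,\Lambda^k .
\end{equation}

In case (i), $g$ is $C^1$ on $F_\ph$ and has a minimum at $y_0$. So $dg(E_i)=0$ for $i\leq k-2$, and we may take $\Lambda=\eps\,|dg(E_{k-1})|$. Since $k\geq3$, (\ref{final}) fails for small $\eps$.

In case (ii), $g\geq0$ implies that the component of $z$ orthogonal to $y_0$ has norm at most $L$. So $g(y)\leq2L|y-y_0|+O(|y-y_0|^2)$, and we may take $\eps=1$, $\Lambda=2L$. Then (\ref{final}) fails if $cL^k$ is less than a constant depending on $n$ and $k$.

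In both cases $u_{\ph,c}>V_\ph$, and Theorem \ref{thmC} concludes.
\end{proof}

\subsection{Non-existence for $k\geq3$}

The barrier below is a boost-invariant relative of Pogorelov's singular solutions of the Monge--Amp\`ere equation.

\begin{proof}[End of the proof of Theorem \ref{thmD}]
Write $x=(x_1,\bar x)$ and $r=|\bar x|$, and set
\[
S(r)=\frac{r^3}{1+r^2},\qquad w(r)=\int_0^r\frac S{\sqrt{1+S^2}},\qquad v(x)=\sqrt{x_1^2+w(r)^2}.
\]
The function $v$ is $1$-Lipschitz, and its graph is invariant under the boosts of the $(x_1,x_{n+1})$-plane. Where $r>0$ it is smooth and spacelike. Computing at $x_1=0$, we find the principal curvatures
\[
\frac{\sqrt{1+S^2}}w,\qquad S',\qquad\frac Sr\quad(n-2\text{ times}).
\]
They all tend to $1$ as $r\to\infty$. As $r\to0$, the first is $O(r^{-4})$ and the others are $O(r^2)$, so $H_k[v]=O(r^{2k-6})$. Since $k\geq3$, we have $H_k[v]\leq c_0$ on $\{r>0\}$ for some $c_0=c_0(n,k)$.

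On the axis $r=0$ we have $v=|x_1|$. So no spacelike function touches $v$ from below at a point of the axis other than the origin. If $\psi$ touches $v$ from below at the origin, then $D^2\psi(0)\leq0$ on the hyperplane $x_1=0$, because $w=O(r^4)$. Its principal curvatures then satisfy $\la_2\leq0$, so they are not in $\Gamma_k$, and $G(D\psi,D^2\psi)=0$. Thus $v$ is a weak supersolution of $H_k=c_0$.

Let $R_0=\int_0^\infty(1-w')<\infty$, so that $r\leq w+R_0$. For $y\in\Sph$,
\[
x\cdot y\leq|x_1||y_1|+(w+R_0)|\bar y|\leq v(x)+R_0|\bar y| .
\]
Hence $\ph_v(y)\leq R_0|y-y_*|$, where $y_*=(1,0,\dots,0)$. Put $s=(c_0/c)^{1/k}$ and $K=R_0c_0^{1/k}$. The function $v_s=s\,v(\cdot/s)$ is a weak supersolution of $H_k=c$, with $v_s(0)=0$ and $\ph_{v_s}(y)\leq Kc^{-1/k}|y-y_*|$.

Assume (\ref{corner}), with $y_0=y_*$ after a rotation. Since $\ph$ is bounded below, there is a constant $C$ such that
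\[
\ph(y)-\ph(y_0)+C|y-y_0|^2\geq Kc^{-1/k}|y-y_0|\qquad\text{on }\Sph .
\]
The function $|y-y_0|^2=2-2y\cdot y_0$ is affine on $\Sph$. After a translation of $\R^{n,1}$ we may therefore assume that $\ph(y_0)=0$ and $\ph\geq\ph_{v_s}$. Proposition \ref{comp} gives
\[
u_{\ph,c}(0)\leq v_s(0)=0\leq V_\ph(0).
\]
By Theorem \ref{thmC}, there is no admissible entire solution with datum $\ph$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba1} P. Bayard. Entire spacelike hypersurfaces of prescribed scalar curvature in Minkowski space. Calc. Var. \textbf{26} (2006) 245--264. arXiv:math/0504440.
\bibitem{Ba2} P. Bayard. Entire scalar curvature flow and hypersurfaces of constant scalar curvature in Minkowski space. Methods Appl. Anal. \textbf{16} (2009) 87--118.
\bibitem{BaSe} P. Bayard, A. Seppi. Entire hypersurfaces of constant scalar curvature in Minkowski space. J. Reine Angew. Math. (2025), doi:10.1515/crelle-2025-0023. arXiv:2408.10042.
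\bibitem{BF} F. Bonsante, F. Fillastre. The equivariant Minkowski problem in Minkowski space. Ann. Inst. Fourier \textbf{67} (2017) 1035--1113.
\bibitem{BSS1} F. Bonsante, A. Seppi, P. Smillie. Entire surfaces of constant curvature in Minkowski 3-space. Math. Ann. \textbf{374} (2019) 1261--1309.
\bibitem{BSS2} F. Bonsante, A. Seppi, P. Smillie. Complete CMC hypersurfaces in Minkowski $(n+1)$-space. Comm. Anal. Geom. \textbf{31} (2023). arXiv:1912.05477.
\bibitem{BCD} S. Brendle, K. Choi, P. Daskalopoulos. Asymptotic behavior of flows by powers of the Gaussian curvature. Acta Math. \textbf{219} (2017) 1--16.
\bibitem{CT} H. I. Choi, A. Treibergs. Gauss maps of spacelike constant mean curvature hypersurfaces of Minkowski space. J. Differential Geom. \textbf{32} (1990) 775--817.
\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. Bull. Amer. Math. Soc. \textbf{27} (1992) 1--67.
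\bibitem{GT} D. Gilbarg, N. S. Trudinger. Elliptic partial differential equations of second order, second edition. Springer-Verlag (1998).
\bibitem{GRW} P. Guan, C. Ren, Z. Wang. Global $C^2$-estimates for convex solutions of curvature equations. Comm. Pure Appl. Math. \textbf{68} (2015) 1287--1325.
\bibitem{L} A. M. Li. Spacelike hypersurfaces with constant Gauss--Kronecker curvature in the Minkowski space. Arch. Math. \textbf{64} (1995) 534--551.
\bibitem{ML} M. Marcus, L. Lopes. Inequalities for symmetric functions and Hermitian matrices. Canad. J. Math. \textbf{9} (1957) 305--312.
\bibitem{RWX2} C. Ren, Z. Wang, L. Xiao. Entire spacelike hypersurfaces with constant $\sigma_{n-1}$ curvature in Minkowski space. arXiv:2005.06109.
\bibitem{RWX} C. Ren, Z. Wang, L. Xiao. The prescribed curvature problem for entire hypersurfaces in Minkowski space. Anal. PDE \textbf{17} (2024) 1--40. arXiv:2007.04493.
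\bibitem{T} A. Treibergs. Entire spacelike hypersurfaces of constant mean curvature in Minkowski space. Invent. Math. \textbf{66} (1982) 39--56.
\bibitem{U} J. Urbas. The Dirichlet problem for the equation of prescribed scalar curvature in Minkowski space. Calc. Var. \textbf{18} (2003) 307--316.
\bibitem{WX1} Z. Wang, L. Xiao. Entire spacelike hypersurfaces with constant $\sigma_k$ curvature in Minkowski space. Math. Ann. \textbf{382} (2022) 1279--1322.
\bibitem{WX2} Z. Wang, L. Xiao. Entire spacelike constant $\sigma_k$ curvature hypersurfaces with prescribed boundary data at infinity. arXiv:2107.03514.
\bibitem{Y} J. Yan. Global curvature estimates for $\sigma_k$ curvature equations with $k\geq n/2$. arXiv:2608.25665.
\end{thebibliography}
\end{document}
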